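\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage{hyperref}

\newcommand{\E}{\operatorname{E}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\Vis}{\operatorname{Vis}}
\newcommand{\polylog}{\operatorname{polylog}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\begin{proof}[Proof of {#1}]}{\end{proof}}

\title{Uniform Sampling Is Universal\\ for Dynamic Graph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Esfandiari, Hajiaghayi and Woodruff \cite{ehw} showed that $\tilde O(n)$ uniformly random edges suffice to approximate the densest subgraph in a dynamic graph stream. They also gave a sufficient condition for other problems to yield to uniform sampling.

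We characterize the power of uniform sampling when several rounds are allowed and each round may filter the edges. A graph problem that ignores edge multiplicities can be solved in dynamic streams with $\tilde O(n)$ space and $\polylog n$ passes \emph{if and only if} it can be solved from $\tilde O(n)$ uniform samples in $\polylog n$ rounds. No other structure is assumed, so approximation, search and promise problems are all covered. In general, a randomized algorithm with $p$ passes and $s$ bits on streams of length $n^{O(\log n)}$ is simulated with $\tilde O(ps)$ samples in $O(p\log n/\log\log n)$ rounds. Polynomial length suffices at the cost of a factor $n^\eta$ in samples, for any fixed $\eta>0$.

We prove a similar theorem for deterministic insertion-only algorithms that tolerate repeated edges. Hence every such one-pass semi-streaming algorithm can be made to handle deletions in $O(\log n/\log\log n)$ passes, which is optimal. All the semi-streaming problems covered by either theorem can also be solved with $\tilde O(n^{3/2})$ quantum queries.
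\end{abstract}

\section{Introduction}

We ask which graph problems can be solved by sampling edges uniformly at random, and whether a streaming algorithm can do anything that sampling cannot.

Esfandiari, Hajiaghayi and Woodruff \cite{ehw}, and independently McGregor et al.\ \cite{mtvv}, proved that $\tilde O(n/\epsilon^2)$ random edges of an $n$-vertex graph determine a $(1-\epsilon)$-approximate densest subgraph. The first of these papers extended the argument to the class of \emph{heavy subgraph problems}. It offered this class as a partial answer to a question that it traces to the 2006 IITK Workshop on Algorithms for Data Streams: what is the structure of the problems that uniform sampling can solve?

Sampling goes much further when it is repeated. One looks at a sample, discards the edges that it makes irrelevant, and samples from the rest. This is the method of Clarkson \cite{clarkson} and of Karger, Klein and Tarjan \cite{kkt}, later called filtering \cite{lmsv} or sample-and-prune \cite{kmvv}. Its analyses use some structure of the problem, such as small bases or submodularity. Each round costs one pass over a dynamic stream. Dynamic streaming algorithms have other tools as well, such as the cancellations in the sketches of Ahn, Guha and McGregor \cite{agm}.

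The known structure theorems for streaming lead to linear sketches. Building on Ganguly \cite{ganguly}, Li, Nguyen and Woodruff \cite{lnw} turned one-pass turnstile algorithms into linear sketches. Ai et al.\ \cite{ahlw} extended this to nonnegative multiplicities and to several passes. These reductions need streams of at least doubly exponential length. Hosseini, Lovett and Yaroslavtsev \cite{hly} obtained polynomial length for modular updates, and recently Jiang, Liu and Yu \cite{jly} did so for one pass over integer updates. Kallaugher and Price \cite{kp} showed that the equivalence fails for very short streams and for streams with bounded multiplicities. A linear measurement may depend on every edge, so these theorems do not bound the number of edges that one has to see.

For insertion-only streams, Feldman et al.\ \cite{fmsss} showed that deterministic algorithms for symmetric total functions can be made mergeable with a quadratic loss in space, and that this fails for promise problems. A quadratic loss is too much for graphs, since $n^2$ bits hold the whole input. Many insertion-only graph algorithms have been extended to deletions, one problem at a time; see the discussion in \cite{lnsw}. Some extra passes can be necessary. Assadi, Kol and Zhang \cite{akz} proved that minimum spanning trees, which take one pass without deletions, take $\Omega(\log n/\log\log n)$ passes with them.

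We work with a universe $U$ of size $N$, larger than a suitable constant. A \emph{set problem} specifies the acceptable answers for each $S\subseteq U$; promise problems are included by accepting every answer outside the promise. In a \emph{graph problem}, $U$ is the set of vertex pairs, possibly with labels such as weights, and $N=n^{\Theta(1)}$. A \emph{dynamic stream} inserts and deletes single copies of elements, and multiplicities never become negative. Its \emph{support} is the set $S$ of elements whose final multiplicity is positive. The algorithm must give an answer acceptable for $S$. The same convention applies to \emph{insertion-only} streams, in which elements may repeat.

An algorithm with space $s$ has state set $\{0,1\}^s$. Its transitions may depend on the pass number and on a read-only random string. Its output depends on the final state and that string. Computation is free. An algorithm is \emph{semi-streaming} if, given any bound $L$ on the length of the stream, it uses $n\polylog(nL)$ bits. Logarithms and entropies are in base two.

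\begin{definition}
A \emph{sampling algorithm} works in rounds. In each round it chooses a \emph{filter} $Q\subseteq U$ and an integer $m$. It receives $\min(m,|S\cap Q|)$ elements of $S\cap Q$, drawn uniformly at random without replacement. It has no other access to $S$. Its number of samples is the total number of elements received.
\end{definition}

The algorithm of \cite{ehw} has one round, with $Q=U$.

\subsection{Our Results}

Our main theorem turns any dynamic streaming algorithm for a set problem into a sampling algorithm. The number of samples is nearly linear in the space, which is what makes the statement meaningful for graphs.

\begin{theorem}\label{thm:dynamic}
Let $1\le r\le\log N$ be an integer. Suppose that a randomized algorithm with $p$ passes and space $s$ solves a set problem with probability at least $1-\delta$ on every dynamic stream of length at most $N^{20r}$. Then a sampling algorithm solves it with probability at least $1-\delta-O(1/N)$, using $pr$ rounds and a total of
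\[
O\big(ps\,N^{1/r}\,r^3\log^2N\big)
\]
samples.
\end{theorem}

For $r=\lceil\log N/\log\log N\rceil$ this is $\tilde O(ps)$ samples. For constant $r$ only streams of polynomial length are involved. Since sampling can in turn be carried out in a stream, we get a characterization.

\begin{corollary}\label{cor:equiv}
A graph problem has a dynamic semi-streaming algorithm with $\polylog n$ passes and error $o(1)$ if and only if it has a sampling algorithm with $\tilde O(n)$ samples, $\polylog n$ rounds and error $o(1)$.
\end{corollary}

Next we show that a deterministic algorithm can be simulated even if it does not handle deletions.

\begin{theorem}\label{thm:insert}
Let $r\ge1$ be an integer and let $0<\delta<1$. Suppose that a deterministic one-pass algorithm with space $s$ solves a set problem on every insertion-only stream of length at most $3rN^2$. Then there is a sampling algorithm with $r$ rounds and $O(s(N/\delta)^{1/r})$ samples per round that reports failure with probability at most $\delta$ and otherwise gives an acceptable answer.
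\end{theorem}

The two theorems move algorithms between models without looking inside them.

\begin{theorem}\label{thm:apps}
Let $\mathcal P$ be a graph problem.
\begin{enumerate}
\item If $\mathcal P$ has a deterministic one-pass insertion-only semi-streaming algorithm, then it has a randomized dynamic semi-streaming algorithm with $O(\log n/\log\log n)$ passes. This bound cannot be improved in general.
\item Suppose that $\mathcal P$ is a problem on unlabeled edges and has either an algorithm as in part 1 or a dynamic semi-streaming algorithm with $\polylog n$ passes. Then $\mathcal P$ can be solved with $\tilde O(n^{3/2})$ quantum queries to the adjacency matrix, and with $\tilde O(\sqrt{n|S|})$ quantum queries to an array listing the edges.
\end{enumerate}
\end{theorem}

Thus minimum spanning tree is a worst case for deletions among all the problems in part 1. The quantum bounds were known for particular problems, such as connectivity \cite{dhhm}, where $n^{3/2}$ is optimal, and spanners and sparsifiers \cite{adw}.

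Theorem \ref{thm:dynamic} also turns sampling lower bounds, which are often easy, into multi-pass streaming lower bounds. Our last theorem gives an example, and shows two ways in which the simulations are tight.

\begin{theorem}\label{thm:lower}
Sampling algorithms with success probability at least $3/5$ obey these bounds.
\begin{enumerate}
\item For some constant $c>0$ and all $n^{-1/2}\le\epsilon\le c$, finding a $(1-\epsilon)$-approximate densest subgraph takes $\Omega(n/\epsilon^2)$ samples, in any number of rounds.
\item Finding a spanning forest with $\tilde O(n)$ samples takes $\Omega(\log n/\log\log n)$ rounds.
\item Some graph problem has a randomized one-pass insertion-only semi-streaming algorithm but takes $\Omega(n^{4/3})$ samples, in any number of rounds.
\end{enumerate}
\end{theorem}

By part 1, finding an approximate densest subgraph of the support of a dynamic stream of length $n^{O(\log n)}$ requires $ps=\tilde\Omega(n/\epsilon^2)$. So polylogarithmically many passes do not improve on the one-pass algorithm of \cite{ehw}, up to logarithmic factors. A spanning forest can be found in one pass in both streaming models \cite{agm}, so by part 2 the number of rounds in both simulations is optimal for one pass. By part 3, Theorem \ref{thm:insert} needs determinism.

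We note three limits of the results. The simulations, like those of \cite{lnw,jly}, need not be computationally efficient. They do not cover algorithms that rely on the absence of repeated edges, or that treat multiplicities as weights; such an algorithm can count edges exactly, which a small sample cannot do. Finally, we do not know whether $\tilde O(ps)$ samples suffice when the algorithm is correct only on streams of polynomial length.

Our proofs borrow several ideas. The use of geometric sampling rates comes from the filtering papers above. Running the algorithm on a random prefix, landing on the target with one last block, and conditioning on the intermediate states is the setup of \cite{hly,jly}, who analyze it by Fourier methods. Extracting fair bits from independent summands goes back to Mineka \cite{mineka}. The new step is to derive the filters from the algorithm itself, and to show that its run can be reproduced without knowing which of the filtered elements are present.

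\section{Insertion-Only Streams}\label{sec:insert}

We start with Theorem \ref{thm:insert}, whose proof is shorter. Let $\Alg$ be the given algorithm, and write $\sigma\cdot w$ for the state it reaches from state $\sigma$ on a word $w$.

We feed $\Alg$ many random blocks made of sampled elements. If a block can be rewritten to contain another element $e$ without changing the state after it, then we may pretend that $e$ was fed. In that case we need not learn whether $e\in S$, and we remove $e$ from the filter. Precisely, in Algorithm \ref{alg:insert} we say that $e$ \emph{fits} block $j$ if $\sigma_{j-1}\cdot w'=\sigma_j$ for some word $w'$ of length at most $2m$ that contains $e$ and otherwise uses only elements of $g^j$. This can be decided without access to $S$.

\begin{algorithm}[ht]
\textbf{Input:} A deterministic algorithm $\Alg$ with space $s$, and sampling access to $S$.

\textbf{Output:} The answer of $\Alg$ on some stream with support $S$, or failure.
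\begin{algorithmic}[1]
\STATE Set $m=\lceil12s(N/\delta)^{1/r}\rceil$ and $Q=U$. Let $\sigma$ be the initial state.
\FOR{$r$ rounds}
\STATE Request $2m$ samples with filter $Q$. Let $R$ be the result.
\IF{$|R|<2m$}
\STATE Return the answer of state $\sigma\cdot R$.
\ENDIF
\STATE Set $\sigma_0=\sigma$.
\FOR{$j=1,\dots,2N$}
\STATE Pick $u\in\{m+1,\dots,2m\}$ and a sequence $g^j$ of $u-1$ distinct elements of $R$, uniformly.
\STATE Keep each entry of $g^j$ independently with probability $1/2$ to get the block $w^j$.
\STATE Set $\sigma_j=\sigma_{j-1}\cdot w^j$.
\ENDFOR
\STATE Remove from $Q$ the set $R$ and all elements that fit at least $N$ blocks. Set $\sigma=\sigma_{2N}\cdot R$.
\ENDFOR
\STATE Report failure.
\end{algorithmic}
\caption{Simulating an Insertion-Only Algorithm}\label{alg:insert}
\end{algorithm}

We use the following standard consequence of the fact that Kullback--Leibler divergence dominates squared Hellinger distance.

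\begin{fact}\label{fc:hell}
If an event has probability $\alpha$ under $P$ and $\alpha'$ under $P'$, then $(\sqrt\alpha-\sqrt{\alpha'})^2\le \mathrm{KL}(P\|P')$.
\end{fact}

\begin{lemma}\label{lm:fit}
Fix the history before a round, and suppose that $S'=S\cap Q$ has at least $2m$ elements. For each $j$, the expected number of elements of $S'\setminus R$ that do not fit block $j$ is at most $6s|S'|/m$.
\end{lemma}

\begin{proof}
Write $\tau=\sigma_{j-1}$. Generate $g^j$ as the first $u-1$ entries of a fresh uniformly random ordering $g=(g_1,\dots,g_{2m})$ of $R$. Then $g$ is a uniformly random sequence of distinct elements of $S'$. It is exchangeable given $\tau$, and $u$ is independent of $(g,\tau)$.

We first show that $g_u$ fails to fit with probability at most $2s/m$. Fix $u$. Insert $g_u$ into $(g_1,\dots,g_{u-1})$ at a uniformly random position $t$, and call the result $h$. By exchangeability, $t$ is independent of $(\tau,h)$. Fix $(\tau,h)$ as well. For $x\in\{0,1\}^u$ let $f(x)$ be the state reached from $\tau$ on the subsequence of $h$ selected by $x$. Let $c(x)$ be the number of coordinates that are constant on the set $f^{-1}(f(x))$. This set has size at most $2^{u-c(x)}$, so for uniform $x$,
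\[
\E[c(x)]\le \E\big[u-\log|f^{-1}(f(x))|\big]=H(f(x))\le s .
\]
The block $w^j$ is selected by a uniform $x$ conditioned on $x_t=0$. If $g_u$ does not fit, then coordinate $t$ is constant on $f^{-1}(f(x))$. This has probability at most $s/u$ without the conditioning, and at most $2s/u\le 2s/m$ with it.

Now replace $g_u$ by a fresh uniform element $e$ of $S'\setminus\{g_1,\dots,g_{u-1}\}$. Given $(u,g_{<u})$, the two have the same distribution. So the divergence of the law of $(u,g_{<u},\tau,g_u)$ from that of $(u,g_{<u},\tau,e)$ is
\[
I(g_u;\tau\mid u,g_{<u})=\frac1m\sum_{v=m+1}^{2m}I(g_v;\tau\mid g_{<v})\le\frac{H(\tau)}m\le\frac sm .
\]
Whether an element fits depends only on this tuple and on the independent coins that select $w^j$. By Fact \ref{fc:hell}, $e$ fails to fit with probability at most $(\sqrt2+1)^2s/m\le6s/m$. The lemma follows, since $e$ is uniform on a subset of $S'$ that contains $S'\setminus R$.
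\end{proof}

\begin{proofof}{Theorem \ref{thm:insert}}
We claim that between rounds, $\sigma$ is the state of $\Alg$ on some stream with support $S\setminus Q$. Consider the elements of $S\setminus R$ that leave $Q$ in one round. There are at most $N$ of them and each fits at least $N$ blocks, so we can assign them distinct blocks that they fit. Rewrite each assigned block to contain its element. No state $\sigma_j$ changes. The resulting blocks, followed by $R$, contain exactly the elements of $S$ that leave $Q$. This proves the claim. Each round adds at most $2N^2+N$ to the length, because $2m\le N$.

If $|R|<2m$, then $R=S\cap Q$. The algorithm then returns the answer of $\Alg$ on a stream with support $S$ and length at most $3rN^2$, and this answer is acceptable.

An element that stays in $Q$ fails to fit more than half of the blocks. By Lemma \ref{lm:fit}, a round multiplies the expectation of $|S\cap Q|$ by at most $12s/m\le1/\lambda$, where $\lambda=(N/\delta)^{1/r}$. Here we count $|S\cap Q|$ as zero once the algorithm has returned. Failure requires $|S\cap Q|\ge2m\ge\lambda$ after $r-1$ rounds. By Markov's inequality this has probability at most $N\lambda^{-r}=\delta$.
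\end{proofof}

The proof works from any initial state. It therefore extends to $p$ passes, with $pr$ rounds and failure probability $p\delta$, provided that $\Alg$ stays correct when the passes present different streams with the same support.

\section{General Dynamic Streams}\label{sec:dynamic}

We now prove Theorem \ref{thm:dynamic}. The argument of Section \ref{sec:insert} tailors the stream to the algorithm, and a randomized algorithm need not be correct on a stream tailored to its coins. So we fix in advance a distribution of streams with support $S$. We then reproduce the output distribution of the algorithm $\Alg$ on these streams.

The stream consists of a long random prefix that does not depend on $S$, and a closing block that moves the multiplicities to random values supported on $S$. The algorithm remembers little about each block of the prefix. For most $e\in S$ it cannot tell how many copies of $e$ the prefix inserted, as long as it is also unsure about the counts of a small set $R$. The final multiplicities of $R$ supply this doubt, if $R\subseteq S$ and they are much larger than that of $e$. The algorithm then cannot tell whether $e\in S$, and the simulator does not need to know.

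\paragraph{The random stream.}
We may assume $ps\le N$, since otherwise we can request all of $S$. Let $D$ be the power of two in $[N^4,2N^4)$, and put
\[
\lambda=N^{1/r},\qquad B=2r\log D,\qquad k=N^2,\qquad G=N^5 .
\]
Give each $e\in U$ an independent \emph{level} $\ell(e)\in\{1,\dots,r\}$, with $\Pr(\ell(e)\ge\ell)=\lambda^{1-\ell}$ for $1\le\ell\le r$. Put $T_e=D^{2\ell(e)-1}$. Given the levels, draw $Y_e$ independently and uniformly from $\{1,\dots,T_e\}$ for $e\in S$, and set $Y_e=0$ for $e\notin S$.

The stream begins with $G$ \emph{segments}. A segment has $k$ \emph{blocks} of each \emph{scale} $b\in\{0,\dots,B-1\}$. The \emph{content} of a block is an independent uniform vector $x\in\{0,1\}^U$, and a block of scale $b$ inserts $2^bx_e$ copies of each $e$. Let $Z$ be $Y$ minus the total inserted by all segments. The closing block changes the multiplicity of each $e$ by $Z_e$, using $|Z_e|$ updates. Within every block the elements come in a fixed order. The stream has support $S$, no multiplicity is ever negative, and the length is at most $3GkN2^B\le N^{20r}$.

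Pick a uniformly random segment $g$. Let $X=(X_1,\dots,X_{Bk})$ be the contents of its blocks, and let $b(j)$ be the scale of block $j$. Let $\omega$ consist of $g$, the levels, and the random string of $\Alg$. For $i\le p$ let $a_i$ be the state in which $\Alg$ enters segment $g$ in pass $i$. Let $a_{p+1}$ be the final state, and write $a=(a_1,\dots,a_{p+1})$.

We call this the \emph{real} experiment. In the \emph{ideal} experiment $(\omega,a)$ has the same law, but $X$ is uniform and independent of $(\omega,a)$. All distances below are in total variation.

\begin{lemma}\label{lm:indep}
The laws of $(\omega,a,X)$ in the two experiments are within distance $N^{-2}$.
\end{lemma}

\begin{proof}
Fix the levels and the random string. Let $X^h$ be the contents of segment $h$, and let $\tau$ list the $p$ states at the ends of the passes. The segments are independent, so
\[
\sum_{h=1}^G I(X^h;\tau,X^{<h})=\sum_{h=1}^G I(X^h;\tau\mid X^{<h})\le H(\tau)\le ps .
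\]
The tuple $a$ is determined by $(\omega,\tau,X^{<g})$. Hence $I(X;a\mid\omega)\le ps/G\le N^{-4}$. As $X$ is uniform and independent of $\omega$, Pinsker's inequality finishes the proof.
\end{proof}

The \emph{trace} $t_i$ lists the states at all block boundaries of segment $g$, including its two ends, in passes $1,\dots,i$. It is a function of $(\omega,a_{\le i},X)$, so it is defined in both experiments. For $x\in\{0,1\}^U$, let $f_{i,j}(x)$ be the $i$ states in which $\Alg$ would leave block $j$ in these passes, if the block had content $x$ and were entered in the states recorded in $t_i$. Put
\[
F_{i,j}=\{x: f_{i,j}(x)=f_{i,j}(X_j)\}.
\]
The trace and the random string determine both $f_{i,j}$ and $F_{i,j}$. The function $f_{i,j}$ is also determined by $(\omega,a_{\le i},X_{<j})$.

Let $V$ consist of $Z$ and the contents of all segments other than $g$. A run agrees with a proposed trace exactly when each piece of the stream leads from one recorded state to the next. This gives the following.

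\begin{fact}\label{fc:rect}
Fix $\omega$ and a value $t$ of the trace. There is a set $\mathcal V(\omega,t)$, not depending on $S$, such that in the real experiment $t_i=t$ if and only if $V\in\mathcal V(\omega,t)$ and $X_j\in F_{i,j}$ for all $j$. In that case $a_{i+1}$ is a function of $(\omega,t,V)$ that does not depend on $S$. In the ideal experiment, given $(\omega,t_i)$, the $X_j$ are independent and uniform on the sets $F_{i,j}$.
\end{fact}

\paragraph{The filters.}
Let $R\subseteq U$ and $e\notin R$, and let $x$ be uniform on $\{0,1\}^U$. Define $\beta_{i,j}(e|R)$ to be the distance between the laws of
\[
\big(f_{i,j}(x),\ x|_{U\setminus(R\cup\{e\})}\big)
\]
given $x_e=0$ and given $x_e=1$. It measures how well block $j$ reveals $x_e$ to someone who knows all other coordinates outside $R$. The \emph{visible} elements are
\[
\Vis_i(R)=\Big\{e\notin R:\ \frac1k\sum_{j:\,b(j)=b}\beta_{i,j}(e|R)>\frac12\ \text{ for some scale }b\Big\}.
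\]
Discarding coordinates cannot increase a distance, so $\Vis_i(R)$ can only shrink as $R$ grows.

Algorithm \ref{alg:dynamic} is the simulator. It keeps the set $K$ of elements received so far. For each $\ell$ it keeps a set $R_\ell\subseteq K$ whose elements have level greater than $\ell$. The rule $\kappa$ in line \ref{ln:next} is defined after Lemma \ref{lm:samples}, which holds for any rule.

\begin{algorithm}[ht]
\textbf{Input:} A randomized $p$-pass algorithm $\Alg$, and sampling access to $S$.

\textbf{Output:} An answer distributed almost as that of $\Alg$ on the random stream.
\begin{algorithmic}[1]
\STATE Draw $\omega$ and $X$. Run $\Alg$ on $g-1$ fresh random segments to get $a_1$.
\STATE Set $K=R_1=\dots=R_{r+1}=\emptyset$.
\FOR{$i=1,\dots,p$}
\STATE Compute $t_i$ from $(\omega,a_{\le i},X)$.
\FOR{$\ell=r,r-1,\dots,1$}
\STATE Add $R_{\ell+1}$ to $R_\ell$.
\WHILE{some $e\in K\cap\Vis_i(R_\ell)$ has level greater than $\ell$}
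\STATE Add the first such $e$ to $R_\ell$. \label{ln:add}
\ENDWHILE
\STATE Request all elements of $S$ in $\{e\in\Vis_i(R_\ell)\setminus K:\ell(e)=\ell\}$, and add them to $K$. \label{ln:sample}
\ENDFOR
\STATE Draw $a_{i+1}$ by the rule $\kappa$. \label{ln:next}
\ENDFOR
\STATE Return the answer of state $a_{p+1}$.
\end{algorithmic}
\caption{Simulating a Dynamic Algorithm}\label{alg:dynamic}
\end{algorithm}

\begin{lemma}\label{lm:samples}
With probability $1-O(1/N)$, Algorithm \ref{alg:dynamic} receives $O(ps\lambda r^3\log^2N)$ elements.
\end{lemma}

\begin{proof}
We first bound $|R_\ell|$. For uniform $x$ let
\[
\Phi_i(R)=\frac1k\sum_{j=1}^{Bk}I\big(f_{i,j}(x);\,x|_{U\setminus R}\big),\qquad \Phi_0=0 .
\]
This is nonnegative and nonincreasing in $R$. The function $f_{i,j}$ appends one state to $f_{i-1,j}$, so $\Phi_i(R)\le\Phi_{i-1}(R)+Bs$. When $e$ joins $R$, the $j$th mutual information drops by
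\[
I\big(x_e;\ f_{i,j}(x),\,x|_{U\setminus(R\cup\{e\})}\big)\ \ge\ \beta_{i,j}(e|R)^2/2,
\]
by the chain rule and Pinsker's inequality. By convexity, each execution of line \ref{ln:add} lowers $\Phi_i(R_\ell)$ by at least $1/8$. So for each $\ell$ that line is executed at most $8Bps$ times in the whole run. Hence $|R_\ell|\le8rBps$ throughout.

Next, when line \ref{ln:sample} is reached, $\Vis_i(R_\ell)$ contains no element $e\in S$ of a level $\ell'>\ell$. If $e\in K$, this is the exit condition of the while loop. If $e\notin K$, then $e$ was not received at level $\ell'$ of this iteration. So $e\notin\Vis_i(R_{\ell'})$, and $R_{\ell'}\subseteq R_\ell$.

Fix $X$ and the random string of $\Alg$. The levels are independent of both. For $\ell<r$, let $J_\ell$ be the union over $i$ of the sets $S\cap\Vis_i(R_\ell)$ at line \ref{ln:sample}. It contains every element received at level $\ell$, and no element of a higher level. It is determined by $a_{\le p}$, the elements of $R_\ell$, and the iterations in which they joined. So it belongs to a family, fixed before the levels are drawn, of at most
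\[
2^{ps}(Np+1)^{8rBps}=\exp(\Lambda)
\]
sets, where $\Lambda=O(psr^2\log^2N)$.

An element of level at least $\ell$ has a higher level with probability $1/\lambda$. Thus a fixed set contains $h$ or more elements of level $\ell$ and none of a higher level with probability at most $(1-1/\lambda)^h$. By a union bound, $J_\ell$ has at most $\lambda(\Lambda+2\ln N)$ elements of level $\ell$, except with probability $N^{-2}$. Finally, the number of elements of $U$ of level $r$ is binomial with mean $\lambda$. It is $O(\lambda+\log N)$ except with probability $N^{-2}$. Summing over the levels proves the lemma.
\end{proof}

\paragraph{The next state.}
Fix $i$, and drop it from $\beta_{i,j}$ and $F_{i,j}$. Take $K$ and the $R_\ell$ as they stand at line \ref{ln:next} of iteration $i$. For a fixed $S$ they are deterministic functions of $(\omega,t_i)$, so they too are defined in both experiments. The \emph{hidden} elements are
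\[
\mathcal H=\{e\notin K:\ e\notin\Vis_i(R_{\ell(e)})\}.
\]
The simulator knows $\mathcal H$, and $K\subseteq S\subseteq K\cup\mathcal H$. For each hidden $e$ we now locate, in segment $g$, one fair bit at every scale that we need. Together these bits form a uniform number that masks $Y_e$.

Consider a block $j$, a set $R$ and an element $e\notin R$. For $z\in\{0,1\}^{U\setminus(R\cup\{e\})}$ and $c\in\{0,1\}$, let $n_c(z)$ be the number of $x\in F_j$ that agree with $z$ and have $x_e=c$. To \emph{test} block $j$ for $(e,R)$, let $z$ be the restriction of $X_j$ and let $c=X_j(e)$. Using fresh coins, declare success with probability $\min(n_0(z),n_1(z))/n_c(z)$.

If $X_j$ is uniform on $F_j$, then given success and $z$, the bit $X_j(e)$ is fair. The probability of success is
\[
\gamma_j(e|R)=\frac2{|F_j|}\sum_z\min(n_0(z),n_1(z)).
\]
Suppose instead that $f_{i,j}$ is fixed and $X_j$ is uniform on the whole cube, so that $F_j$ is random. Then the expectation of $\gamma_j(e|R)$ is the sum of $\min(n_0(z),n_1(z))/2^{N-1}$ over all $z$ and all values of $F_j$. This is the overlap of the two laws that define $\beta_j$. That is,
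\begin{equation}\label{eq:overlap}
\E[\gamma_j(e|R)]=1-\beta_j(e|R).
\end{equation}

Go through the pairs $(e,b)$ with $e\in\mathcal H$ and $2^b<DT_e$ in a fixed order. Note that $DT_e\le2^B$. For each pair, reserve the first $\lfloor N/6\rfloor$ unreserved blocks of scale $b$ that have $\gamma_j(e|R_{\ell(e)})\ge1/6$. These reservations depend on $X$ only through $t_i$. Test the reserved blocks for $(e,R_{\ell(e)})$, and call the first successful one the \emph{carrier} of $(e,b)$.

If some pair has too few blocks to reserve or has no carrier, set $\Gamma=\bot$. Otherwise let the \emph{record} $\Gamma$ consist of
\begin{itemize}
\item the identity of every carrier,
\item the full content of every other block of segment $g$, and
\item for the carrier of $(e,b)$, its content outside $R_{\ell(e)}\cup\{e\}$.
\end{itemize}
When $\Gamma\ne\bot$, write the total inserted by segment $g$ as
\[
\sum_j2^{b(j)}X_j=w+\xi ,
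\]
where $w$ comes from the recorded coordinates and $\xi$ from the others.

\begin{lemma}\label{lm:mask}
Fix $\omega$ and a trace, draw the $X_j$ independently and uniformly from the sets $F_j$, and condition on a record $\Gamma\ne\bot$. Then:
\begin{enumerate}
\item the $\xi_e$ with $e\in\mathcal H$ are independent, and $\xi_e$ is uniform on $\{0,\dots,DT_e-1\}$;
\item $0\le\xi_e\le NT_e/D$ for $e\in K$;
\item $\xi_e=0$ for all other $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditioning is a separate event for each block and its test coins, so the blocks remain independent. All sets $R_\ell$ lie in $K$. Hence a coordinate $e\notin K$ goes unrecorded only in the carriers of $e$, where it is a fair bit. These bits are the binary digits of $\xi_e$. This gives parts 1 and 3.

A coordinate $e\in K$ goes unrecorded only in carriers of elements $e'$ with $e\in R_{\ell(e')}$. Such an $e'$ has $\ell(e')<\ell(e)$, so its carriers together add less than $DT_{e'}\le T_e/D$ to $\xi_e$. This gives part 2.
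\end{proof}

Let $\mathcal B$ be the box of integer vectors $\zeta$ with
\[
1\le\zeta_e\le T_e-NT_e/D\ \ (e\in K),\qquad
-(D-1)T_e<\zeta_e\le0\ \ (e\in\mathcal H),\qquad
\zeta_e=0\ \ \text{otherwise}.
\]
For a value $v$ of $V$, let $u(v)$ be the net change made by the closing block and the segments other than $g$. In the real experiment $u(V)+w=Y-\xi$.

We can now state the rule $\kappa$. The simulator generates $\Gamma$ from its own $X$. It picks $v$ uniformly from the finite set
\[
\mathcal V^*=\{v\in\mathcal V(\omega,t_i):\ u(v)+w\in\mathcal B\},
\]
and computes $a_{i+1}$ from $(\omega,t_i,v)$ as in Fact \ref{fc:rect}. If $\Gamma=\bot$ or $\mathcal V^*$ is empty, it uses a fixed state. This needs no knowledge of $S$ beyond the samples already received. For fixed $S$, the law of the resulting state depends only on $\Theta=(\omega,t_i,\Gamma)$. We denote it by $\kappa(\Theta)$.

In the real experiment, let $\mathcal E$ be the event that $\Gamma\ne\bot$ and $Y-\xi\in\mathcal B$. The next two lemmas show that the rule is exact on $\mathcal E$, and that $\mathcal E$ is very likely.

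\begin{lemma}\label{lm:exact}
In the real experiment, given $\Theta$ and $\mathcal E$, the state $a_{i+1}$ has law $\kappa(\Theta)$.
\end{lemma}

\begin{proof}
Fix $\omega$, a trace $t$ and a record $\Gamma_0\ne\bot$. Given $\omega$, the vector $Y$, the contents $X$, the test coins and the other segments are independent. Also, all contents of the other segments are equally likely. So by Fact \ref{fc:rect},
\[
\Pr(t_i=t,\ \Gamma=\Gamma_0,\ V=v\mid\omega)=C\cdot\mathbf 1[v\in\mathcal V(\omega,t)]\cdot{\Pr}'\big(Y-\xi=u(v)+w\big).
\]
Here $C$ does not depend on $v$. Under $\Pr'$, the vector $\xi$ is distributed as in Lemma \ref{lm:mask}, and $Y$ is independent of $\xi$ and has its original law given the levels.

We claim that for every $\zeta\in\mathcal B$,
\[
{\Pr}'(Y-\xi=\zeta)=\prod_{e\in K}\frac1{T_e}\ \prod_{e\in\mathcal H}\frac1{DT_e}.
\]
For $e\in K$, the number $\zeta_e+\xi_e$ lies in $\{1,\dots,T_e\}$ whatever $\xi$ is. So given $\xi$ and the other coordinates of $Y$, the equations $Y_e=\zeta_e+\xi_e$ for $e\in K$ hold with probability $\prod_{e\in K}1/T_e$. For $e\in\mathcal H$, the number $Y_e-\zeta_e$ lies in $\{0,\dots,DT_e-1\}$, whether or not $e\in S$. So the equations $\xi_e=Y_e-\zeta_e$ for $e\in\mathcal H$ hold with probability $\prod_{e\in\mathcal H}1/(DT_e)$. On all other coordinates $Y_e=\xi_e=\zeta_e=0$. This proves the claim.

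It follows that $V$ is uniform on $\mathcal V^*$ given $\Theta$ and $\mathcal E$.
\end{proof}

\begin{lemma}\label{lm:likely}
In the real experiment, $\mathcal E$ has probability $1-O(N^{-2})$.
\end{lemma}

\begin{proof}
Parts 2 and 3 of Lemma \ref{lm:mask} hold for every outcome with $\Gamma\ne\bot$. So $\mathcal E$ follows from these two events:
\begin{itemize}
\item[(a)] $\Gamma\ne\bot$, and $T_e\le\xi_e<(D-1)T_e$ for all $e\in\mathcal H$;
\item[(b)] $NT_e/D<Y_e\le T_e-NT_e/D$ for all $e\in S$.
\end{itemize}
Event (b) fails with probability at most $2N^2/D\le2N^{-2}$. Event (a) depends only on $(\omega,a,X)$ and the test coins. By Lemma \ref{lm:indep} it suffices to bound its failure probability in the ideal experiment.

There, fix $(\omega,a)$ and reveal $X_1,X_2,\dots$ in order. The function $f_{i,j}$ is known before $X_j$ is revealed. By \eqref{eq:overlap}, for fixed $R$ and $e\notin R$, the numbers $\gamma_j(e|R)-1+\beta_j(e|R)$ are martingale differences in $[-1,1]$. By Azuma's inequality, their average over one scale is below $-1/6$ with probability at most $\exp(-k/72)$. There are at most $2^NNB$ choices of $R$, $e$ and the scale. Since $k=N^2$, with probability $1-\exp(-\Omega(N^2))$ this happens for none of them.

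Assume so; this is a property of $(\omega,t_i)$. Then for each $e\in\mathcal H$, the average of $\gamma_j(e|R_{\ell(e)})$ over each scale is at least $1/2-1/6=1/3$. So at least $N^2/6$ blocks of that scale have $\gamma_j(e|R_{\ell(e)})\ge1/6$, and all reservations can be made. By Fact \ref{fc:rect}, some pair has no carrier with probability at most $NB(5/6)^{\lfloor N/6\rfloor}$. Given $\Gamma\ne\bot$, Lemma \ref{lm:mask} shows that the rest of (a) fails with probability at most $2N/D$.
\end{proof}

\begin{proofof}{Theorem \ref{thm:dynamic}}
Fix $i$, and let $a'$ be drawn from $\kappa(\Theta)$. By Lemmas \ref{lm:exact} and \ref{lm:likely}, the laws of $(\Theta,a_{i+1})$ and $(\Theta,a')$ in the real experiment are within distance $O(N^{-2})$. Both pairs are generated from $(\omega,a,X)$ and fresh coins. So by Lemma \ref{lm:indep} the same bound holds in the ideal experiment.

In the ideal experiment, $a_{i+1}$ is independent of $X$ and the test coins given $(\omega,a_{\le i})$. Let $\mu_i$ be its conditional law. The bound above says that the expected distance between $\mu_i$ and $\kappa(\Theta)$ is $O(N^{-2})$.

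The triple $(\omega,X,a_1)$ has the same law in Algorithm \ref{alg:dynamic} and in the ideal experiment. Couple the two processes one step at a time. They first differ at any given step with probability $O(N^{-2})$, so they differ at all with probability $O(p/N^2)=O(1/N)$. In the ideal experiment $(\omega,a_{p+1})$ has its real law. The real stream has support $S$ and is independent of the random string of $\Alg$. Hence Algorithm \ref{alg:dynamic} gives an acceptable answer with probability at least $1-\delta-O(1/N)$.

The algorithm has $pr$ rounds. To make the bound of Lemma \ref{lm:samples} hold always, let each round request one element more than the remaining budget, and stop if the budget is exceeded. This adds $O(1/N)$ to the error.
\end{proofof}

\section{Applications}\label{sec:apps}

We first implement sampling algorithms in other models, and then prove the lower bounds.

\subsection{Handling Deletions}

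An $L_0$-sampler \cite{jst} returns a uniform element of the support of a dynamic stream of length $L$, or reports that the support is empty. It uses $\polylog(NL)$ bits and has error $N^{-c}$, for any constant $c$. Run $O(m\log N)$ independent samplers on the updates that lie in $Q$, and keep the first $m$ distinct results. If $|S\cap Q|\le2m$, then with high probability every element is drawn. Otherwise each draw is new with probability at least $1/2$ until $m$ are found. So one pass with $m\polylog(NL)$ bits implements one round. The filter need not be stored, since it is determined by the random string and the earlier samples.

\begin{proofof}{Corollary \ref{cor:equiv}}
We have just turned sampling algorithms into streaming algorithms. For the converse, apply Theorem \ref{thm:dynamic} with $r=\lceil\log N/\log\log N\rceil$ and $L=N^{20r}$. Then $\log L=O(\log^2n)$, so $s=\tilde O(n)$. Also $N^{1/r}\le\log N$.
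\end{proofof}

\begin{proofof}{the first part of Theorem \ref{thm:apps}}
Apply Theorem \ref{thm:insert} with the same $r$ and $\delta=1/N$, and implement each round by a pass. For optimality, note that a minimum spanning forest can be maintained deterministically under insertions, with or without repeats. With weights at most $O(n^2)$, any dynamic semi-streaming algorithm for it needs $\Omega(\log n/\log\log n)$ passes \cite{akz}.
\end{proofof}

\subsection{Quantum Queries}

\begin{proofof}{the second part of Theorem \ref{thm:apps}}
By Theorem \ref{thm:dynamic} or Theorem \ref{thm:insert}, there is a sampling algorithm with $\tilde O(n)$ samples and $\polylog n$ rounds. Let $N'$ be the number of entries in the input matrix or array. If $h\ge1$ entries are marked, quantum search \cite{bbht} finds a uniformly random one with $\tilde O(\sqrt{N'/h})$ queries, without knowing $h$. It detects that $h=0$ with $\tilde O(\sqrt{N'})$ queries. In both cases the error is polynomially small.

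To implement a round, mark the edges in $Q$ that this round has not yet found, and search repeatedly. A round that receives $m'$ edges costs
\[
\tilde O\Big(\sqrt{N'}+\sum_{h=1}^{m'}\sqrt{N'/h}\Big)=\tilde O\big(\sqrt{N'(m'+1)}\big)
\]
queries. The total is $\tilde O(\sqrt{N'n})$.
\end{proofof}

\subsection{Densest Subgraph}

In the lower bounds we implement a round by \emph{scanning} $Q$ in a uniformly random order, until $m$ elements of $S$ are found or $Q$ is exhausted. We count these orders among the coins of the algorithm. We write $M$ for its bound on the number of samples. The density of a vertex set $T$ is $|E(T)|/|T|$, where $E(T)$ is the set of edges inside $T$.

\begin{proofof}{the first part of Theorem \ref{thm:lower}}
Let $k=\lfloor n/2\rfloor$, and let $\eta=C\epsilon\le1/4$ for a large constant $C$. Take a clique on $k$ vertices and a set $W$ of $k$ further vertices. Each $v\in W$ gets an independent uniform sign $\theta_v$. It is joined to each clique vertex independently with probability $1/2+\eta\theta_v$. With probability at least $0.9$, at least $k/3$ signs are positive and
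\[
\sum_{v\in W}\big|\deg(v)-k/2-\eta k\theta_v\big|\le50k^{3/2}.
\]
Assume this, and let $\Delta(T)=|E(T)|-k|T|/2$. For every $T$,
\[
\Delta(T)\le\sum_{v\in T\cap W}(\deg(v)-k/2)\le\eta k\sum_{v\in T\cap W}\theta_v+50k^{3/2}.
\]
The clique together with the positive vertices has $\Delta\ge\eta k^2/3-50k^{3/2}-k/2\ge\eta k^2/4$, since $\eta\sqrt k$ is at least a large constant. So the optimal density is at least $k/2+\eta k/8$. A $(1-\epsilon)$-approximate solution $T$ then has density at least $k/2+\eta k/16$. This forces $|T|\ge k$, so $\Delta(T)\ge\eta k^2/16$ and
\[
\sum_{v\in T\cap W}\theta_v\ge k/20 .
\]
The output satisfies this inequality with probability at least $1/2$. A set independent of $\theta$ satisfies it with probability at most $\exp(-k/800)$. Hence the output has $\Omega(k)$ bits of mutual information with $\theta$.

Each newly scanned pair between $W$ and the clique is an edge with conditional probability at least $1/4$. So at most $4M$ such pairs are scanned in expectation. Given $\theta$ and the past, each outcome has divergence $O(\eta^2)$ from a fair bit. By the chain rule the mutual information is $O(M\eta^2)$, and so $M=\Omega(n/\epsilon^2)$.
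\end{proofof}

\subsection{Spanning Forests}

\begin{proofof}{the second part of Theorem \ref{thm:lower}}
We use bipartite graphs with $n$ vertices on each side. Add a final round that requests the edges of the output forest. The new algorithm has $\rho$ rounds and at most $M'=M+2n$ samples. When it succeeds, it has received an edge at every non-isolated vertex. We may assume that $\lambda=n^{1/\rho}\ge2$. We show that $M'=\Omega(n\lambda/\rho^2)$, which implies the claim.

Give each left vertex an independent uniform type $\theta\in\{0,\dots,\rho\}$, and include each of its pairs independently with probability $\lambda^{-\theta}$. For the analysis only, extend each scan until it has met $2M'$ edges or exhausted its filter. The extended scans meet at most $2\rho M'$ edges in total.

Fix a left vertex $v$. Let $C_t$ be the set of pairs at $v$ scanned in the first $t$ rounds of the run in which the edges of $v$ are removed. These sets are independent of the type and edges of $v$. The true run agrees with that run until it scans an edge at $v$. If $v$ has type $\rho$, the true run receives an edge at $v$ with probability at least $\frac35(1-1/e)>0.3$. This probability is also at most $\Pr(|C_\rho|\ge n/10)+0.1$. So $|C_\rho|\ge n/10$ with probability at least $0.2$.

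In that case let $t\ge1$ be the least index with $|C_t|\ge\lambda^t/10$. With probability $1/(\rho+1)$, the type of $v$ is $t-1$. Then $C_{t-1}$ contains no edge with probability at least $0.9$. Independently, $C_t\setminus C_{t-1}$ contains at least $\lambda/20$ edges in expectation.

If $C_{t-1}$ contains no edge, round $t$ has the same filter and order in both runs. The part scanned in the modified run contains at most $M'+n\le2M'$ edges of the true graph, so the extended scan meets all of them. Hence the extended scans meet $\Omega(\lambda/\rho)$ edges at $v$ in expectation. Summing over $v$ gives $2\rho M'=\Omega(n\lambda/\rho)$.
\end{proofof}

\subsection{Randomized Insertion-Only Algorithms}

A randomized insertion-only algorithm can pick a random element and watch what arrives after it. A similar ability underlies the separations in \cite{kp}, and sampling cannot imitate it.

\begin{proofof}{the third part of Theorem \ref{thm:lower}}
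Let $q$ be a large prime and $n=q^3$. Identify the $q^6$ pairs of a complete bipartite graph with $n$ vertices on each side with $q^4$ disjoint copies of the plane $\mathbb F_q^2$. In a no-instance, $S$ meets every plane in the graph of a polynomial of degree at most one, which we call a line. In a yes-instance, one of these lines is replaced by a parabola, the graph of a polynomial of degree exactly two.

The streaming algorithm marks each point independently with probability $10/q$, using its random string. When a marked point arrives and is not being followed, the algorithm starts to follow it. It stores the point together with the next distinct points of the same plane until it holds three. It answers yes if they are not collinear, and otherwise discards them. If this never produces a yes, it answers no.

In a yes-instance, one of the first $q-2$ distinct points of the parabola is marked with probability at least $0.99$, and following it exposes the parabola. At any time, a followed point is one of the two most recently seen distinct points of its plane. These at most $2q^4$ points do not depend on the marks. So by a Chernoff bound and a union bound over the $L$ updates, with high probability only $O(n+\log L)$ points are ever followed at once. The algorithm stops if this bound is exceeded, and is therefore semi-streaming.

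For the lower bound, choose all lines independently and uniformly. Let $\pi_h$ be the probability that the sampling algorithm receives a point of plane $h$. Then $\sum_h\pi_h\le M$. Fix the coins and the other lines. Let $C$ be the set of points of plane $h$ that are scanned if that plane is empty, and let $\mu=|C|/q$. The true run agrees with this run unless the curve in plane $h$ meets $C$, and in that case it receives a point of plane $h$.

A random line contains each point with probability $1/q$ and each two points with probability at most $1/q^2$. By the second moment method, it meets $C$ with probability at least $\mu/(1+\mu)\ge\min(1,\mu)/2$. A random parabola meets $C$ with probability at most $\min(1,\mu)$. So replacing line $h$ by a random parabola changes the run with probability at most $3\pi_h$. Success probability $3/5$ requires $3\pi_h\ge1/5$ for every $h$. Hence $M\ge q^4/15=\Omega(n^{4/3})$.
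\end{proofof}

\begin{thebibliography}{99}\small

\bibitem{agm} K.~J. Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In \emph{SODA}, 2012.

\bibitem{ahlw} Y.~Ai, W.~Hu, Y.~Li, and D.~P. Woodruff. New characterizations in turnstile streams with applications. In \emph{CCC}, 2016.

\bibitem{adw} S.~Apers and R.~de Wolf. Quantum speedup for graph sparsification, cut approximation and Laplacian solving. In \emph{FOCS}, 2020.

\bibitem{akz} S.~Assadi, G.~Kol, and Z.~Zhang. Optimal multi-pass lower bounds for MST in dynamic streams. arXiv:2312.04674, 2023.

\bibitem{bbht} M.~Boyer, G.~Brassard, P.~H{\o}yer, and A.~Tapp. Tight bounds on quantum searching. \emph{Fortschritte der Physik}, 46, 1998.

\bibitem{clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42(2), 1995.

\bibitem{dhhm} C.~D\"urr, M.~Heiligman, P.~H{\o}yer, and M.~Mhalla. Quantum query complexity of some graph problems. \emph{SIAM Journal on Computing}, 35(6), 2006.

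\bibitem{ehw} H.~Esfandiari, M.~Hajiaghayi, and D.~P. Woodruff. Applications of uniform sampling: Densest subgraph and beyond. arXiv preprint, June 2015.

\bibitem{fmsss} J.~Feldman, S.~Muthukrishnan, A.~Sidiropoulos, C.~Stein, and Z.~Svitkina. On distributing symmetric streaming computations. \emph{ACM Transactions on Algorithms}, 6(4), 2010.

\bibitem{ganguly} S.~Ganguly. Lower bounds on frequency estimation of data streams. In \emph{CSR}, 2008.

\bibitem{hly} K.~Hosseini, S.~Lovett, and G.~Yaroslavtsev. Optimality of linear sketching under modular updates. In \emph{CCC}, 2019.

\bibitem{jly} C.~Jiang, Y.~Liu, and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. arXiv:2604.22052, 2026.

\bibitem{jst} H.~Jowhari, M.~Sa\u{g}lam, and G.~Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. In \emph{PODS}, 2011.

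\bibitem{kp} J.~Kallaugher and E.~Price. Separations and equivalences between turnstile streaming and linear sketching. In \emph{STOC}, 2020.

\bibitem{kkt} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{Journal of the ACM}, 42(2), 1995.

\bibitem{kmvv} R.~Kumar, B.~Moseley, S.~Vassilvitskii, and A.~Vattani. Fast greedy algorithms in MapReduce and streaming. In \emph{SPAA}, 2013.

\bibitem{lmsv} S.~Lattanzi, B.~Moseley, S.~Suri, and S.~Vassilvitskii. Filtering: A method for solving graph problems in MapReduce. In \emph{SPAA}, 2011.

\bibitem{lnw} Y.~Li, H.~L. Nguyen, and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. In \emph{STOC}, 2014.

\bibitem{lnsw} Y.~P. Liu, H.-A. Nguyen, V.~Shah, and D.~P. Woodruff. A nearly optimal min-cut algorithm for dynamic streams. arXiv:2610.34097, 2026.

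\bibitem{mtvv} A.~McGregor, D.~Tench, S.~Vorotnikova, and H.~T. Vu. Densest subgraph in dynamic graph streams. In \emph{MFCS}, 2015.

\bibitem{mineka} J.~Mineka. A criterion for tail events for sums of independent random variables. \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete}, 25, 1973.

\end{thebibliography}

\end{document}
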